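\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CD}{\operatorname{CD}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cT}{{\mathcal T}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title{Weak curvature conditions and normed tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study tangent cones of locally doubling $\CD(K,\infty)$ spaces, and in
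particular of $\CD(K,N)$ spaces, that need not be infinitesimally Hilbertian.
We show that if the cotangent norms are uniformly smooth of some power type
$p>3/2$, then almost every point has a tangent cone which is a
finite-dimensional normed space with Lebesgue measure. Nothing is assumed
about branching, collapsing, Ahlfors regularity or uniqueness of tangent cones.

The splitting theorem, which fails in this setting, is replaced by a rigidity
theorem for spaces with a global linear chart. Its proof combines a transport
inequality with velocity averaging.
\end{abstract}

\maketitle

Lott--Villani \cite{LV} and Sturm \cite{Sturm} used optimal transport to define
lower Ricci curvature bounds for a measured length space $(X,d,\nu)$. A basic
question is how much of the structure theory of Cheeger and Colding \cite{CC}
follows from this definition. A first step was taken in \cite{LV2}, where a
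local Poincar\'e inequality was obtained when geodesics are almost everywhere
unique. Rajala \cite{Rajala} removed the uniqueness assumption. By Cheeger's
theorem \cite{Cheeger}, Lipschitz functions on a $\CD(K,N)$ space can therefore
be differentiated. This does not yet say that the space looks like a vector
space at small scales, since Carnot groups and Laakso spaces also have such a
differentiable structure.

For infinitesimally Hilbertian spaces the question has been answered. Gigli,
Mondino and Rajala \cite{GMR} showed that almost every point has a Euclidean
tangent cone, and Mondino and Naber \cite{MN} went on to prove rectifiability.
Both results rest on Gigli's splitting theorem \cite{Gigli}, which already fails
for normed spaces.

Without the Hilbertian condition, the results known to us assume that the volume
of small balls is comparable to a power of the radius. Magnabosco, Mondino and
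Rossi \cite{MMR} proved rectifiability when this power is less than five and
tangent cones are almost everywhere unique. The bound on the power was removed
in \cite{Carnot}, by showing that nonabelian sub-Finsler Carnot groups satisfy
no $\CD(K,N)$ condition. Li \cite{Li} proved rectifiability, without uniqueness
of tangent cones, when the power equals $N$.

In this paper we make no such assumption on the measure or on the tangent cones.
We suppose instead that the norms on the cotangent spaces have modulus of
smoothness of power type $p>3/2$. Equivalently, the tangent norms have modulus
of convexity of power type less than three. Our main result,
Theorem~\ref{main}, says that a locally doubling $\CD(K,\infty)$ space with this
property has, at almost every point, a tangent cone which is a normed space with
Lebesgue measure. This contains the theorem of \cite{GMR}. The hypothesis is
one-sided and does not make the Laplacian uniformly elliptic near any covector:
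the unit sphere of a tangent norm may have corners, and its Gauss curvature may
vanish almost everywhere.

The result falls short of the general problem in two respects. We do not treat
arbitrary norms. We also do not show that all of the tangent cones at a typical
point are normed spaces, or that $X$ is rectifiable.

As in \cite{GMR}, we start by taking iterated tangent cones, an idea that goes
back to Preiss \cite{Preiss} and Le Donne \cite{LeDonne}. Together with Cheeger's
theory, this gives a tangent cone $Y$ with a single harmonic chart
$\varphi:Y\to V$, in which the norm has constant coefficients. The problem is to
show that $\varphi$ is injective.

We first use the convexity of the entropy to construct solutions of the
Hamilton--Jacobi equation on $Y$ that stay close, in energy, to a given linear
function. The argument is related to the HWI inequality of Otto and Villani
\cite{OV} and to the hypercontractivity estimates of Bobkov, Gentil and Ledoux
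\cite{BGL}. We then show that the translations of $V$ lift to a
measure-preserving action of $V$ on $Y$. That lines of $V$ can be lifted is known
from \cite{Cheeger,CKS}. The points here are that the lifts are unique and that
they commute.

The action need not be by isometries, and we have no a priori Lipschitz bound
for it, so a geodesic of $Y$ could still pass from one orbit to another. We
exclude this in the last section. Each of our solutions of the Hamilton--Jacobi
equation may have a large gradient, but it almost solves a transport equation
along the orbits. The gradients therefore cancel when one averages over the
direction of transport. This is the velocity averaging effect of Golse, Lions,
Perthame and Sentis \cite{GLPS}, and we use it in the manner of DiPerna, Lions
and Meyer \cite{DLM}. Averaging lemmas were applied to the Euclidean eikonal
equation, in a different way, by Jabin and Perthame \cite{JP}.

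The appendix treats the variational problem from which the solutions are
obtained.

\section{Linear charts} \label{charts}

A measured length space $(X,d,\nu)$ will be a complete separable length space,
not reduced to a point, with a Borel measure that is finite and positive on
balls. It is {\em locally doubling} if for each $R$ there is a $D$ such that
$\nu[B_{2r}(x)]\le D\,\nu[B_r(x)]$ for all $x$ and all $r\le R$. It is then
proper and geodesic. It is {\em doubling} if $D$ does not depend on $R$.

We write $\Ent(\rho)=\int\rho\log\rho\,d\nu$ for the entropy of a probability
measure $\rho\,\nu$. The space is $\CD(K,\infty)$ if any two probability measures
with finite entropy and finite second moment are joined by {\em some}
Wasserstein geodesic along which $\Ent$ satisfies the $K$-convexity inequality.
Such a geodesic has the form $\mu_t=(e_t)_*\Pi$, where $\Pi$ is a probability
measure on geodesics $\gamma:[0,1]\to X$ and $e_t(\gamma)=\gamma_t$. A
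$\CD(K,N)$ space with $N<\infty$ is locally doubling and $\CD(K,\infty)$.

A {\em tangent cone} at $x$ is a pointed measured Gromov--Hausdorff limit of
$(X,r_i^{-1}d,c_i\nu,x)$, where $r_i\to0$ and the $c_i$ are normalizing
constants. We let $\Lip_c(X)$ denote the compactly supported Lipschitz
functions, and put
\[
|\nabla f|(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},\qquad
|\nabla^- f|(x)=\limsup_{y\to x}\frac{[f(x)-f(y)]_+}{d(x,y)}.
\]
A function $f$ is {\em differentiable} at $x$ with respect to a Lipschitz map
$\varphi:X\to\R^n$ if there is a unique linear form $df(x)$ with
\[
f(y)-f(x)=df(x)\bigl(\varphi(y)-\varphi(x)\bigr)+o(d(x,y)).
\]
A {\em chart} of dimension $n$ is a set of positive measure, together with such
a map, on which every Lipschitz function is almost everywhere differentiable.

We will use the following known results.
\begin{itemize}
\item[(F1)] \cite{Rajala} A $\CD(0,\infty)$ space satisfies the Poincar\'e
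inequality $\int_{B_r(x)}|f-\langle f\rangle|\,d\nu\le
Cr\int_{B_{2r}(x)}|\nabla f|\,d\nu$ for Lipschitz $f$. Here $\langle f\rangle$ is
the mean over $B_r(x)$ and $C$ is universal.
\item[(F2)] \cite[Theorems 4.38, 6.1 and 10.2]{Cheeger} Suppose that $X$ is
doubling and satisfies this inequality. Then countably many charts cover almost
all of $X$, and their dimensions are bounded in terms of the doubling constant.
If $f$ is Lipschitz then $|\nabla f|$ is its minimal weak upper gradient. In
particular $|\nabla^-f|=|\nabla f|$ almost everywhere, as $|\nabla^-f|$ is an
upper gradient. For almost all $x$, any limit $\ell$ of $(f-f(x))/r_i$ on a
tangent cone at $x$ is $|\nabla f|(x)$-Lipschitz, has
$|\nabla\ell|=|\nabla f|(x)$ almost everywhere, and minimizes
$\int|\nabla\ell|^2$ under compactly supported perturbations.
\item[(F3)] \cite[Theorems 4.9 and 6.8]{GMS} The $\CD(K,\infty)$ condition passes
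to pointed measured Gromov--Hausdorff limits. Along such a convergent sequence,
the Cheeger energy is lower semicontinuous under $L^2$-convergence of functions.
\item[(F4)] \cite[Theorem 3.2]{GMR} If $X$ is locally doubling then for almost
all $x$, a tangent cone at any point of a tangent cone at $x$ is again a tangent
cone at $x$.
\item[(F5)] \cite[Section 3]{AGS}, \cite{LV3} If $f$ is a bounded Lipschitz
function on a length space then
$Q_tf(y)=\inf_x\bigl[f(x)+d(x,y)^2/2t\bigr]$ is Lipschitz in $(y,t)$. For each
$y$, one has $\partial_tQ_tf+\frac12|\nabla Q_tf|^2=0$ for almost all $t$.
\end{itemize}

Let $V$ be a normed space of dimension $n\ge1$. We write $\|\cdot\|$ for the
norms of both $V$ and $V^*$.

\begin{definition} \label{lindef}
A linear chart on a measured length space $(Y,d,\nu)$ is a $1$-Lipschitz map
$\varphi:Y\to V$ with the following properties.
\begin{itemize}
\item[(i)] At almost every point, $|\nabla(\xi\circ\varphi)|=\|\xi\|$ for all
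$\xi\in V^*$.
\item[(ii)] Every Lipschitz function is almost everywhere differentiable with
respect to $\varphi$.
\item[(iii)] For all $f\in\Lip_c(Y)$, one has $\int_Y df\,d\nu=0$.
\end{itemize}
\end{definition}

It follows from (i) and (ii) that $|\nabla f|=\|df\|$ almost everywhere.

\begin{example}
The projection of a sub-Finsler Carnot group to its abelianization is a linear
chart. Thus a linear chart need not be injective, even in the presence of a
doubling measure and a Poincar\'e inequality.
\end{example}

\begin{theorem} \label{rigid}
Let $(Y,d,\nu)$ be a doubling $\CD(0,\infty)$ space with a linear chart
$\varphi:Y\to V$. Suppose that there are $p\in(\frac32,2]$ and $C<\infty$ such
that
\begin{equation} \label{Vsmooth}
\|\xi+\tau\eta\|^2+\|\xi-\tau\eta\|^2\le 2+C\tau^p
\end{equation}
whenever $\xi,\eta$ are in the unit ball of $V^*$ and $\tau\in[0,1]$. Then
$\varphi$ is an isometry onto $V$, and $\varphi_*\nu$ is a multiple of Lebesgue
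measure.
\end{theorem}

The proof occupies Sections \ref{HJ}--\ref{averaging}. We first give the
consequences.

\section{From linear charts to normed tangent cones} \label{cones}

\begin{definition} \label{smoothdef}
Given $p\in(1,2]$, a measured length space $(X,d,\nu)$ is infinitesimally
$p$-smooth if there is a measurable function $S:X\to[0,\infty)$ such that for all
$1$-Lipschitz functions $f,g$ and all $\tau\in[0,1]$,
\begin{equation} \label{psmooth}
|\nabla(f+\tau g)|+|\nabla(f-\tau g)|\le 2+S\tau^p
\qquad\text{almost everywhere.}
\end{equation}
\end{definition}

This holds if almost every cotangent norm has modulus of smoothness of power
type $p$. The constant is allowed to be an unbounded function of the point.

\begin{theorem} \label{main}
Let $(X,d,\nu)$ be a locally doubling $\CD(K,\infty)$ space that is
infinitesimally $p$-smooth for some $p>\frac32$. Then at almost every point of
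$X$, some tangent cone is a finite-dimensional normed space equipped with a
multiple of Lebesgue measure. If $X$ is $\CD(K,N)$ then the dimension of this
normed space is at most $N$.
\end{theorem}

In particular, if such a space is Ahlfors regular then its dimension is an
integer. There is also a uniform statement.

\begin{theorem} \label{uniform}
Given $K$, $D$, $S$, $p>\frac32$ and $\delta>0$, there is a $c>0$ with the
following property. Let $X$ be a $\CD(K,\infty)$ space that has doubling constant
$D$ for radii at most one, and that satisfies \eqref{psmooth} with the constant
$S$. Then each ball of radius $r\le\min(1,\diam X)$ contains a ball, of some
radius $r'\ge cr$, whose Gromov--Hausdorff distance from the $r'$-ball of a
finite-dimensional normed space is at most $\delta r'$.
\end{theorem}

Both theorems will follow from the next lemma.

\begin{lemma} \label{family}
Fix $p>\frac32$ and $S_0<\infty$. Let $\cT$ be a nonempty family of doubling
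$\CD(0,\infty)$ spaces, with a common doubling constant, which contains all
tangent cones of its members. Suppose that each member is a pointed limit of
$\CD(-1,\infty)$ spaces $(X_i,d_i,\nu_i,x_i)$ that satisfy \eqref{psmooth} with
functions $S_i$, where $\nu_i[\{S_i>S_0\}\cap B_R(x_i)]\to0$ for every $R$. Then
$\cT$ contains a finite-dimensional normed space with a multiple of Lebesgue
measure.
\end{lemma}

\begin{proof}
By (F1) and (F2), there is a largest integer $n$ that occurs as the dimension of
a chart in a member of $\cT$. As distance functions have $|\nabla f|=1$, we have
$n\ge1$. Let $\varphi':Y'\to\R^n$ be the map of such a chart. Choose a point $y$
of the chart at which $\|\xi\|=|\nabla(\xi\circ\varphi')|(y)$ is a norm on
$(\R^n)^*$, and at which the last assertion of (F2) applies to
$\xi\circ\varphi'$ for all rational $\xi$. Let $V$ be $\R^n$ with the dual norm.
Let $(Y,d,\nu)\in\cT$ be a tangent cone at $y$, on which the rescalings of
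$\varphi'$ converge to $\varphi:Y\to V$. We check the hypotheses of
Theorem~\ref{rigid}.

By (F2) and the density of the rational $\xi$, the map $\varphi$ is
$1$-Lipschitz and satisfies Definition~\ref{lindef}(i). Hence at almost every
point of any chart of $Y$, the linear map that sends $\xi$ to the differential
of $\xi\circ\varphi$ in that chart is injective. It is bijective by the
maximality of $n$. This gives Definition~\ref{lindef}(ii).

Next, realize the convergence $X_i\to Y$ in a common metric space $Z$. Given
$\xi,\eta$ in the unit ball of $V^*$, extend $\xi\circ\varphi$ and
$\eta\circ\varphi$ to $1$-Lipschitz functions $f,g$ on $Z$. Let $\chi\ge0$ be a
Lipschitz function on $Z$ with bounded support that is not identically zero on
$Y$. Let $\psi_k(t)$ be the distance from $t\in\R$ to $k^{-1}{\mathbb Z}$. Put
$F=\chi\cdot\psi_k(f\pm\tau g)$. On $X_i$ we have
$|\nabla F|\le\chi|\nabla(f\pm\tau g)|+O(1/k)$, while almost everywhere on $Y$ we
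have $|\nabla F|=\chi\|\xi\pm\tau\eta\|+O(1/k)$. The errors are supported in
$\supp\chi$. Applying (F3) to $F$ and letting $k\to\infty$ gives
\[
\|\xi\pm\tau\eta\|^2\int_Y\chi^2\,d\nu\le
\liminf_{i\to\infty}\int_{X_i}\chi^2\,|\nabla(f\pm\tau g)|^2\,d\nu_i .
\]
The two numbers $|\nabla(f\pm\tau g)|$ are at most $2$ and differ by at most
$2\tau$. Where $S_i\le S_0$, the sum of their squares is therefore at most
$\frac12(2+S_0\tau^p)^2+2\tau^2$. This proves \eqref{Vsmooth}.

In particular, $H=\frac12\|\cdot\|^2$ is continuously differentiable on $V^*$.
If $\xi$ is rational and $f\in\Lip_c(Y)$ then by (F2), the function
$t\mapsto\int[H(\xi+t\,df)-H(\xi)]\,d\nu$ has a minimum at $t=0$. Thus
$\int df(DH(\xi))\,d\nu=0$. The vectors $DH(\xi)$ span $V$, so
Definition~\ref{lindef}(iii) holds. The lemma now follows from
Theorem~\ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Almost every $x$ satisfies (F4) and is a density point of $\{S\le S_0\}$ for some
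$S_0$. The tangent cones at $x$ have a common doubling constant, and they are
$\CD(0,\infty)$ by (F3). We apply Lemma~\ref{family} to this family. The bound on
the dimension comes from the Bishop--Gromov inequality \cite{LV,Sturm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Otherwise there are balls $B_{r_i}(x_i)\subset X_i$ for which the conclusion
fails with $c=1/i$. After rescaling them to radius one and passing to a
subsequence, the pointed spaces converge to some $(X_\infty,x_\infty)$. Let $\cT$
be the family of limits of $(X_\infty,s_j^{-1}d,c_j\nu,y_j)$ with $s_j\to0$ and
$y_j\to x_\infty$. By diagonal arguments, $\cT$ satisfies the hypotheses of
Lemma~\ref{family}. So for some $s<\frac14$ and some $y\in B_{1/4}(x_\infty)$,
the ball $B_s(y)$ is $\frac12\delta s$-close to a ball in a normed space. For
large $i$, the corresponding ball of radius $sr_i$ in $X_i$ gives a
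contradiction.
\end{proof}

\section{Nonnegative Ricci curvature and the Hamilton--Jacobi equation}
\label{HJ}

From now on we assume the hypotheses of Theorem~\ref{rigid}. We fix $o\in Y$ and
write $|x|=d(o,x)$. By doubling, $\nu[B_R(o)]$ grows at most polynomially.

Put $H(\xi)=\frac12\|\xi\|^2$ and $v(\xi)=DH(\xi)\in V$. The map
$\xi\mapsto v(\xi)$ is odd and surjective, though not necessarily injective. The
vector $v=v(\xi)$ is characterized by $\|v\|=\|\xi\|$ and $\xi(v)=\|\xi\|^2$. Put
\[
\cB_\xi(\eta)=H(\xi+\eta)-H(\xi)-\eta(v(\xi))\ge0,\qquad
\omega_\xi(s)=\sup_{\|\eta\|\le s}\cB_\xi(\eta).
\]
In the estimates that follow, $\xi$, $\xi'$ and $s$ range over fixed bounded
sets. The constants $C$ may depend on these sets, on $(Y,d,\nu,o)$ and on $V$.

\begin{lemma}
For any bounded set $\Omega\subset V^*$,
\begin{equation} \label{omega}
\omega_\xi(s)\le Cs^p,\qquad
\|v(\xi')-v(\xi)\|\le C\|\xi'-\xi\|^{p-1},\qquad
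\int_\Omega\omega_\xi(s)\,d\xi\le Cs^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\cB_\xi(\eta)\le H(\xi+\eta)+H(\xi-\eta)-2H(\xi)$. By \eqref{Vsmooth} and
homogeneity, this is at most $C(\|\xi\|+\|\eta\|)^{2-p}\|\eta\|^p$, which gives
the first inequality. For the second, take $\|\eta\|=\|\xi'-\xi\|$ in
$\eta(v(\xi')-v(\xi))\le\cB_\xi(\xi'-\xi+\eta)$.

For the third, choose a basis $\{e_j\}$ of $V^*$ such that the convex hull of the
$\pm e_j$ contains the unit ball. By convexity,
$\omega_\xi(s)\le\sum_j[H(\xi+se_j)+H(\xi-se_j)-2H(\xi)]$. Integrate this against
a smooth cutoff function and move the second differences onto the cutoff.
\end{proof}

Fix $\xi$ and put $v=v(\xi)$. We subtract the linear function
$\xi\circ\varphi$ from the quadratic cost, and define
\begin{equation} \label{cost}
c_\xi(x,y)=\tfrac12d(x,y)^2-\xi\bigl(\varphi(y)-\varphi(x)\bigr)+H(\xi)
\ \ge\ \tfrac12\bigl(d(x,y)-\|\xi\|\bigr)^2 .
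\end{equation}
The zero set of $c_\xi$ is
\[
\Gamma_v=\{(x,y)\ :\ \varphi(y)-\varphi(x)=v,\ d(x,y)=\|v\|\}.
\]
For a locally Lipschitz function $G$ on $Y\times[0,1]$, put
$D_vG=\partial_tG+dG_t(v)$. If $G$ has compact support then
Definition~\ref{lindef}(iii) gives
\begin{equation} \label{parts}
\int_YG_t\,d\nu-\int_YG_0\,d\nu=\int_0^t\!\!\int_YD_vG\,d\nu\,ds .
\end{equation}

Let $\eps\in(0,1]$ and let $u_0$ be a locally Lipschitz function of at most
linear growth. Define $f_t$ and $u_t$, for $t\in[0,1]$, by
\begin{equation} \label{ut}
f_t=Q_t(\xi\circ\varphi+\eps u_0)=\xi\circ\varphi-tH(\xi)+\eps u_t .
\end{equation}
The values of $f_t$ on a ball only involve the values of $f_0$ on a larger ball,
so (F5) applies. We obtain
\begin{equation} \label{HJeq}
u_1(y)=\min_x\Bigl[u_0(x)+\frac{c_\xi(x,y)}\eps\Bigr],\qquad
D_vu=-\frac1\eps\,\cB_\xi(\eps\,du_t)\quad\text{almost everywhere.}
\end{equation}

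Let $\theta$ be a smooth nonincreasing function that equals one on $(-\infty,0]$
and zero on $[1,\infty)$. The cutoff functions
$\chi^\pm(x,t)=\theta(|x|\mp t\|v\|-R)$ satisfy $\pm D_v\chi^\pm\ge0$. Applying
\eqref{parts} to $\chi^+e^{-u}$ and letting $R\to\infty$ gives
\begin{equation} \label{mono}
\int_Ye^{-u_0}\,d\nu+\frac1\eps\int_0^1\!\!\int_Y\cB_\xi(\eps\,du_t)\,
e^{-u_t}\,d\nu\,dt\ \le\ \int_Ye^{-u_1}\,d\nu .
\end{equation}

We call a Lipschitz function $W$ on $Y$ a {\em weight} if $W(x)-|x|$ is bounded.
The next proposition says that after a weight is slightly modified, its
evolution loses very little in \eqref{mono}. Apart from the Poincar\'e
inequality, this is the only use of the curvature bound in the proof of
Theorem~\ref{rigid}.

\begin{proposition} \label{key}
Let $W$ be an $L$-Lipschitz weight and put $Z=\int e^{-W}d\nu$. Let
$\eps\in(0,1]$ and suppose that $\kappa=\omega_\xi(2\eps L)/\eps$ is at most one.
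Then there is a function $u_0$ as above, with $\int e^{-u_1}d\nu<\infty$, such
that
\begin{gather}
\int_Y\bigl(\cosh(u_0-W)-1\bigr)e^{-W}\,d\nu\le\kappa Z, \label{key1}\\
\int_Ye^{-u_1}\,d\nu-\int_Ye^{-u_0}\,d\nu\le2\kappa Z. \label{key2}
\end{gather}
In addition, $\eps^2|\nabla u_t|^2(x)\le C(1+|x|)$, where $C$ depends on $W$ but
not on $\eps$.
\end{proposition}

\begin{proof}
By adding a constant to $W$, we may assume that $Z=1$. For a probability measure
$\pi$ on $Y\times Y$ with finite first moment and with marginals $\rho\,\nu$ and
$\sigma\,\nu$, put
\begin{equation} \label{J}
J(\pi)=\int\Bigl(\frac{c_\xi(x,y)}\eps+2W(x)\Bigr)d\pi(x,y)
+\Ent(\rho)+\Ent(\sigma).
\end{equation}
By Lemma~\ref{variational}, the minimum $J_0$ of $J$ is attained at some $\pi$,
and there is a $u_0$ such that
\begin{equation} \label{EL}
\rho=e^{u_0-2W+J_0/2},\qquad\sigma=e^{-u_1+J_0/2}.
\end{equation}
Furthermore, $\pi$ is concentrated on
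$\Sigma=\{(x,y):f_1(y)-f_0(x)=\frac12d(x,y)^2\}$, and
\begin{equation} \label{growth}
\eps^2|\nabla u_t|^2(x)\le C(1+|x|)\ \text{ on } Y,\qquad
d(x,y)^2\le C(1+|x|)\ \text{ on }\Sigma .
\end{equation}
We will show that $J_0\ge-\kappa$. The main step is the inequality
\begin{equation} \label{HWI}
\Ent(\sigma)-\Ent(\rho)\ge\int_Y(d\log\rho)\bigl(v(df_0)\bigr)\,\rho\,d\nu .
\end{equation}
The integral converges, by \eqref{growth} and the finiteness of the first moment.

In order to have finite second moments, multiply $\pi$ by $e^{-a|x|^2}$, with
$a>0$, and normalize. Let $\rho_a$ and $\sigma_a$ be the densities of the new
marginals. We have $f_1(y)-f_0(x)\le\frac12d(x,y)^2$ everywhere, and one
transference plan between these marginals is concentrated on $\Sigma$. Hence so
is every optimal one. Let $\mu_t=(e_t)_*\Pi$ be a Wasserstein geodesic from
$\rho_a\nu$ to $\sigma_a\nu$ given by the $\CD(0,\infty)$ condition. The function
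$h=\log\rho_a$ is locally Lipschitz. Jensen's inequality gives
$\Ent(\mu_t)\ge\int h\,d\mu_t$, with equality at $t=0$. Thus
\begin{equation} \label{quot}
\Ent(\sigma_a)-\Ent(\rho_a)\ge\frac{\Ent(\mu_t)-\Ent(\mu_0)}t
\ge\int\frac{h(\gamma_t)-h(\gamma_0)}t\,d\Pi(\gamma).
\end{equation}

For $\Pi$-almost all $\gamma$, both $h$ and $f_0$ are differentiable at
$x=\gamma_0$, and $\|df_0(x)\|=|\nabla^-f_0|(x)$. Let $\ell$ be the length of
$\gamma$. The function $f_0+\frac12d(\cdot,\gamma_1)^2$ has a minimum at $x$.
This gives $\|df_0(x)\|\le\ell$ and $f_0(\gamma_t)-f_0(x)\ge(t-t^2/2)\ell^2$. Any
limit point $w$ of $(\varphi(\gamma_t)-\varphi(x))/t$, as $t\to0$, therefore
satisfies $\|w\|\le\ell$ and $df_0(x)(w)\ge\ell^2$. These inequalities force
$w=v(df_0(x))$. By \eqref{growth}, the last integrand in \eqref{quot} is bounded
by a multiple of $(1+|x|)^2$. Letting $t\to0$ gives \eqref{HWI} with
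$(\rho_a,\sigma_a)$ in place of $(\rho,\sigma)$.

Now let $a\to0$. The ratios $\rho_a/\rho$ and $\sigma_a/\sigma$ are uniformly
bounded and tend to one almost everywhere, so the entropies converge. The term
coming from $d(a|x|^2)$ is bounded by a multiple of
$\int a\,e^{-a|x|^2}(1+|x|)^{3/2}\rho\,d\nu$, which tends to zero. This proves
\eqref{HWI}.

As $\rho$ and $d\rho$ are integrable, Definition~\ref{lindef}(iii) implies that
$\int d\rho(v)\,d\nu=0$. So in \eqref{HWI} we may replace $v(df_0)$ by
$v(df_0)-v=D\cB_\xi(\eps\,du_0)$. Now $d\log\rho=du_0-2\,dW$, and the convexity
of $\cB_\xi$ gives
\[
(\eps\,du_0-2\eps\,dW)\bigl(D\cB_\xi(\eps\,du_0)\bigr)
\ge\cB_\xi(\eps\,du_0)-\cB_\xi(2\eps\,dW)\ge-\eps\kappa .
\]
Thus $\Ent(\sigma)-\Ent(\rho)\ge-\kappa$. Since $c_\xi\ge0$, and since
$\Ent(\rho)+\int W\rho\,d\nu\ge0$ by Jensen's inequality, it follows that
\[
J_0=\frac1\eps\int c_\xi\,d\pi+\bigl(\Ent(\sigma)-\Ent(\rho)\bigr)
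+2\Bigl(\Ent(\rho)+\int W\rho\,d\nu\Bigr)\ge-\kappa .
\]

By \eqref{EL} and \eqref{mono}, the integrals of $e^{u_0-2W}$, $e^{-u_1}$ and
$e^{-u_0}$ are all at most $e^{\kappa/2}\le1+\kappa$. The sum of the first and
the third is $2\int\cosh(u_0-W)e^{-W}d\nu$. This gives \eqref{key1}. It also gives
$\int e^{-u_0}d\nu\ge1-\kappa$, and hence \eqref{key2}. Finally, as $J_0\ge-1$,
Lemma~\ref{variational} shows that the constant in \eqref{growth} does not depend
on $\eps$.
\end{proof}

\section{Construction of the translations} \label{translations}

In this section we lift the translations of $V$ to $Y$. The map $T_v$ below is
the lift of $w\mapsto w-v$.

\begin{theorem} \label{action}
There are measure-preserving maps $T_v:Y\to Y$, for $v\in V$, such that for all
$v,w\in V$ and almost all $y$,
\begin{equation} \label{Tv}
\varphi(T_vy)=\varphi(y)-v,\qquad d(T_vy,y)=\|v\|,\qquad T_vT_wy=T_{v+w}y .
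\end{equation}
The operators $U(v)g=g\circ T_v$ are strongly continuous in $v$ on $L^r(Y)$, for
$1\le r<\infty$. If $g$ is locally Lipschitz then
\begin{equation} \label{generator}
U(a+w)g-U(a)g=-\int_0^1U(a+tw)\bigl(dg(w)\bigr)\,dt\qquad(a,w\in V).
\end{equation}
\end{theorem}

We prepare for the proof with three lemmas. By a {\em $v$-coupling} we mean a
measure on $\Gamma_v$ both of whose marginals are $\nu$.

\begin{lemma}
For each $v\in V$, there is a $v$-coupling.
\end{lemma}

\begin{proof}
Write $v=v(\xi)$. If $u_0=0$ then $u_t\ge0$ and $D_vu\le0$. Applying
\eqref{parts} to $\chi^-u$ shows that $u_t=0$. Hence for each $y$ there is an $x$
with $(x,y)\in\Gamma_v$.

Suppose that $g,h\in\Lip_c(Y)$ satisfy $g(x)\le h(y)$ on $\Gamma_v$, and take
$u_0=-g$. By the preceding paragraph and the local nature of $Q_t$, the functions
$u_t$ vanish outside a compact set that does not depend on $\eps$. From
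\eqref{parts}, $\int u_1\,d\nu\le-\int g\,d\nu$. As $\eps$ decreases to zero,
$u_1(y)$ increases to $\min\{-g(x):(x,y)\in\Gamma_v\}\ge-h(y)$. Thus
$\int g\,d\nu\le\int h\,d\nu$.

It follows that $\int(h-g)\,d\nu$ is a well-defined positive linear functional on
the space of functions $h(y)-g(x)$ on $\Gamma_v$. Each element of
$C_c(\Gamma_v)$ is dominated by such a function. By the extension theorem of
M.~Riesz, the functional is given by a positive measure on $\Gamma_v$. This
measure is a $v$-coupling.
\end{proof}

Put $v=v(\xi)$ and $v'=v(\xi')$. On $\Gamma_{v'}$, the cost $c_\xi$ has the
constant value
\begin{equation} \label{b}
b=\cB_{\xi'}(\xi-\xi').
\end{equation}

\begin{lemma} \label{tail}
Let $\lambda$ be a measure on triples $(x,x',y)$ whose $(x,y)$-marginal is a
$v$-coupling and whose $(x',y)$-marginal is a $v'$-coupling. If $\eps\in(0,1]$,
$\eps\ge b$ and $r>0$ then
\[
\int_{\{r\le d(x,x')<2r\}}e^{-|y|}\,d\lambda\ \le\
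\frac C\eps\,\omega_\xi\Bigl(\frac{C\eps}r\Bigr).
\]
\end{lemma}

\begin{proof}
Fix an upper bound $M$ for $\|v\|+\|v'\|$. As $d(x,x')\le M$ almost everywhere,
we may assume that $r\le M$. By doubling, a maximal $\frac r4$-separated set is
the union of at most $C$ sets $N_j$ that are $4r$-separated. Put
$a_j=\min\bigl(1,[2-\frac4r\,d(\cdot,N_j)]_+\bigr)$. If $r\le d(x,x')<2r$ then
$a_j(x)=1$ and $a_j(x')=0$ for some $j$. So it is enough to estimate, for a fixed
$j$, the integral over the set $E$ of triples with $a_j(x)=1$, $a_j(x')=0$ and
$d(x,x')\le M$.

The weight $W=|\cdot|+(M+4)a_j$ is $\frac Cr$-Lipschitz, and $W(x')\le W(x)-4$ on
$E$. The number $\kappa$ of Proposition~\ref{key} is at most
$\omega_\xi(C\eps/r)/\eps$. If $\kappa>1$ then there is nothing to prove, since
$e^{-|y|}\lambda$ has finite mass. Otherwise let $u_0$ be given by the
proposition. The functions $e^{-W(x)}$, $e^{-W(x')}$ and $e^{-|y|}$ are comparable
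$\lambda$-almost everywhere. By \eqref{key1}, the triples for which $|u_0-W|>1$
at $x$ or at $x'$ contribute at most $C\kappa$. For almost all of the other
triples in $E$,
\[
u_1(y)\le u_0(x')+b/\eps\le u_0(x)-1,
\]
and so $e^{-u_1(y)}-e^{-u_0(x)}\ge C^{-1}e^{-|y|}$. But the left-hand side of the
last inequality is nonnegative $\lambda$-almost everywhere, by \eqref{HJeq}, and
its integral is at most $C\kappa$, by \eqref{key2}.
\end{proof}

Take $\xi'=\xi$ and let $\eps\to0$. As $\omega_\xi(s)=o(s)$, we find that $x=x'$
almost everywhere, however two $v$-couplings are glued along $y$. Hence the
$v$-coupling is unique. Gluing it to itself with $x$ and $x'$ conditionally
independent shows that it is given by a map $x=T_vy$. This map preserves $\nu$
and satisfies the first two equations in \eqref{Tv}. The transpose of the
$v$-coupling is the $(-v)$-coupling, so $T_{-v}=T_v^{-1}$.

Put $\delta(y)=d(T_vy,T_{v'}y)$. If $0<b\le1$ and $0<s\le1$ then we can apply
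Lemma~\ref{tail} with $\eps=b$ and $r=2^jb/s$, and sum over $j\ge0$. The result
is
\begin{equation} \label{ui}
\int_{\{\delta\ge b/s\}}\delta\,e^{-|y|}\,d\nu\le
C\sum_{j=0}^\infty\frac{\omega_\xi(C2^{-j}s)}{2^{-j}s}.
\end{equation}
This also holds if $b=0$, as then $v=v'$. Taking $s=\|\xi'-\xi\|$ and using
\eqref{omega} and \eqref{b} gives
\begin{equation} \label{holder}
\int_Y\delta\,e^{-|y|}\,d\nu\le C\|\xi'-\xi\|^{p-1}.
\end{equation}
(This is trivial when $\|\xi'-\xi\|$ is not small.) If $v(\xi_i)\to v$ then the
$\xi_i$ subconverge to some $\xi$ with $v(\xi)=v$. Thus \eqref{holder} implies the
strong continuity of $U$.

\begin{lemma} \label{derivative}
Equation \eqref{generator} holds.
\end{lemma}

\begin{proof}
We may assume that $g\in\Lip_c(Y)$. Given $\zeta\in\Lip_c(Y)$, put
\[
F(v)=\int_Y\zeta\,U(v)g\,d\nu,\qquad
A(v)=\int_Y\zeta\,U(v)(dg)\,d\nu=\int_Y\bigl(U(-v)\zeta\bigr)\,dg\,d\nu\in V^* .
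\]
These are continuous, and we must show that $dF=-A$. By \eqref{holder} and the
second formula for $A$, the function $\xi\mapsto A(v(\xi))$ is locally H\"older
continuous with exponent $p-1$.

{\em Step 1.} Fix a unit covector $\eta$. For $h>0$ put $\xi'=\xi+h\eta$ and
$E_h(\xi)=F(v')-F(v)+A(v)(v'-v)$. We claim that for bounded $\Omega\subset V^*$,
\begin{equation} \label{oh}
\int_\Omega|E_h(\xi)|\,d\xi=o(h).
\end{equation}
Put
\[
e(x,r)=\sup_{0<d(x,x')\le r}
\frac{|g(x')-g(x)-dg(x)(\varphi(x')-\varphi(x))|}{d(x,x')}.
\]
For almost all $x$, this is at most $2\Lip(g)$ and tends to zero with $r$. Since
$\varphi(T_{v'}y)-\varphi(T_vy)=v-v'$,
\[
|E_h(\xi)|\le\int_Y|\zeta(y)|\,\delta(y)\,e(T_vy,\delta(y))\,d\nu(y).
\]
Fix $\tau\in(0,1)$ and put $s=\tau h$. The set $\{\delta<b/s\}$ contributes at
most $C\frac bs\int_Be(x,b/s)\,d\nu(x)$, where $B$ is a fixed ball. By
\eqref{omega}, $b/s\le Ch^{p-1}/\tau$ tends to zero uniformly in $\xi$, and
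$\int_\Omega b\,d\xi\le Ch^2$. After integration over $\Omega$, this contribution
is therefore $o(h)$. By \eqref{ui} and the last inequality in \eqref{omega}, the
integrated contribution of $\{\delta\ge b/s\}$ is at most $Cs=C\tau h$. Letting
$h\to0$ and then $\tau\to0$ proves \eqref{oh}.

{\em Step 2.} We claim that if $v_i=v(\xi_i)$ and $\|\xi_1-\xi_0\|=r\le1$ then
\begin{equation} \label{sewing}
|F(v_1)-F(v_0)+A(v_0)(v_1-v_0)|\le Cr^{2p-2}.
\end{equation}
Put $G(\xi)=F(v(\xi))+A(v_0)(v(\xi))$. Let $\Omega\subset B_{2r}(\xi_0)$ be a ball
with center $\xi_*$ and radius $r'$. As $H$ is convex, the total variation of the
measure $D^2H=Dv$ is controlled by its trace. Integrating the trace against a
cutoff function, and then integrating by parts with $v(\xi)-v(\xi_*)$ as
primitive, gives $|Dv|(2\Omega)\le C(r')^{n-1}(r')^{p-1}$. On $\Omega$ we have
$\|A(v(\xi))-A(v_0)\|\le Cr^{p-1}$. Hence by \eqref{oh},
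\[
\limsup_{h\to0}\frac1h\int_\Omega|G(\xi+h\eta)-G(\xi)|\,d\xi
\le Cr^{p-1}(r')^{n+p-2}.
\]
By the Poincar\'e inequality for functions of bounded variation, the mean
oscillation of $G$ on $\Omega$ is at most $Cr^{p-1}(r')^{p-1}$. Since $G$ is
continuous, summing over dyadic balls that shrink to $\xi_0$ and to $\xi_1$ gives
\eqref{sewing}.

{\em Step 3.} Let $L=\frac12\|\cdot\|^2$ on $V$, so that $v(\xi)=v$ if and only if
$\xi$ belongs to the subdifferential $\partial L(v)$. The derivative $DL$ has
locally bounded variation. Given $w$, for almost all $a$ the function
$t\mapsto DL(a+tw)$ therefore has bounded essential variation on $[0,1]$. Its
one-sided limits at $t$ lie in the convex set $\partial L(a+tw)$. If we fill in
its jumps by segments then we obtain a continuous curve of finite length in
$V^*$, along which $v(\xi)$ moves monotonically from $a$ to $a+w$. We sum
\eqref{sewing} over partitions of this curve with mesh tending to zero. As
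$2p-2>1$, we get
\[
F(a+w)-F(a)=-\int_0^1A(a+tw)(w)\,dt .
\]
By continuity, this holds for all $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{action}]
Only the group law remains. If $G$ is locally Lipschitz on $Y\times[0,1]$ then
\eqref{generator} and the strong continuity of $U$ give the product rule
\begin{equation} \label{duhamel}
U(a-tv)G_t-U(a)G_0=\int_0^tU(a-sv)(D_vG)_s\,ds .
\end{equation}

Put $\Theta(u)=1/(1+e^u)$, so that
$|\Theta'(u)|\le\min(1,e^{-u})\le e^{-u/2}$. Fix a weight $W$, on which the
constants may now depend, and put $g=\Theta(W)$. For small $\eps$, let $u_t$ be
given by Proposition~\ref{key}, in which $\kappa\le C\eps^{p-1}$. Put
\begin{equation} \label{geps}
g^\eps_t=\Theta(u_t).
\end{equation}
From \eqref{HJeq}, \eqref{mono} and \eqref{key2},
\begin{equation} \label{L1}
\int_0^1\!\!\int_Y|D_vg^\eps|\,d\nu\,dt\le
\frac1\eps\int_0^1\!\!\int_Y\cB_\xi(\eps\,du_t)\,e^{-u_t}\,d\nu\,dt
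\le C\eps^{p-1}.
\end{equation}
By \eqref{duhamel} with $a=0$, the function $g^\eps_t-U(tv)g^\eps_0$ has
$L^1$-norm at most $C\eps^{p-1}$. It is also bounded by one. Next,
\[
|g^\eps_0-g|^2\le4\bigl(e^{-u_0/2}-e^{-W/2}\bigr)^2
\le8\bigl(\cosh(u_0-W)-1\bigr)e^{-W}.
\]
Using \eqref{key1}, we conclude that
\begin{equation} \label{L2}
\|g^\eps_t-U(tv)g\|_{L^2}\le C\eps^{(p-1)/2}\qquad(0\le t\le1).
\end{equation}

We now take $G=g^\eps$ and $t=1$ in \eqref{duhamel}, and let $\eps\to0$. This
gives $U(a-v)U(v)g=U(a)g$. The linear span of the functions $\Theta(W)$ contains
$\Lip_c(Y)$, because $\Theta^{-1}(\Theta(|\cdot|)+\tau h)$ is a weight when
$h\in\Lip_c(Y)$ and $\tau$ is small. Hence $T_vT_{a-v}=T_a$ almost everywhere.
\end{proof}

\section{Velocity averaging and rigidity} \label{averaging}

We first set up Fourier analysis along the orbits. Identify $V$ with $\R^n$. By
\eqref{Tv}, for almost all $y$ the map $w\mapsto T_{-w}y$ is distance-preserving
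on ${\mathbb Q}^n$. It extends to an isometric embedding $\iota_y:V\to Y$ with
$\varphi(\iota_y(w))=\varphi(y)+w$. For each $w$, we have $\iota_y(w)=T_{-w}y$
for almost all $y$.

Put $Y_0=\varphi^{-1}([0,1)^n)$. Given a function $f$ on $Y$, define $\tilde f$
on $V\times Y_0$ by $\tilde f(w,y)=f(\iota_y(w))$. The map $T_{-w}$ preserves
$\nu$ and, up to null sets, carries $Y_0$ to $\varphi^{-1}([0,1)^n+w)$. Hence for
$f\ge0$,
\begin{equation} \label{fubini}
\int_V\int_{Y_0}\tilde f\,d\nu\,dw=\int_Yf\,d\nu .
\end{equation}
We say that $f$ has {\em orbital gradient} $\partial f:Y\to V^*$ if for almost
all $y$, the distributional gradient of $\tilde f(\cdot,y)$ is
$\widetilde{\partial f}(\cdot,y)$. By \eqref{generator}, a locally Lipschitz
function has $\partial f=df$.

The next lemma is a form of the averaging lemmas of \cite{GLPS,DLM}.

\begin{lemma} \label{average}
Let $s\in(0,1)$ and $r\in(1,2)$. Suppose that $v_1,\dots,v_m\in V$ satisfy
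\begin{equation} \label{spread}
\frac1m\sum_{i=1}^m\frac{s^2}{(k\cdot v_i)^2+s^2}\le C_0s
\qquad\text{for all Euclidean unit vectors }k.
\end{equation}
Let $f_i\in L^2(Y)$ have orbital gradients in $L^2$, with
$\partial f_i(v_i)=\alpha_i+\beta_i$, where $\alpha_i\in L^2$ and
$\beta_i\in L^2\cap L^r$. Then for each ball $B\subset Y$,
\[
\int_B\Bigl\|\frac1m\sum_i\partial f_i\Bigr\|\,d\nu\le
C\max_i\Bigl(s^{1/2}\|\partial f_i\|_{L^2}+s^{-1/2}\|\alpha_i\|_{L^2}
+s^{-1}\|\beta_i\|_{L^r}\Bigr),
\]
where $C$ only depends on $V$, $C_0$, $r$ and $\nu[B]$.
\end{lemma}

\begin{proof}
By \eqref{fubini}, we can work on $V\times Y_0$, where $B$ becomes a set of
measure $\nu[B]$. Take the Fourier transform in $w$, with dual variable $k$. Put
\[
q_i(k)=(k\cdot v_i)^2+s^2|k|^2,\qquad M_i(k)=\frac{s^2|k|^2}{q_i(k)},\qquad
N_i(k)=\frac{(k\cdot v_i)\,k}{q_i(k)}.
\]
Then $\widehat{\partial f_i}=M_i\widehat{\partial f_i}+N_i\widehat{\alpha_i}
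+N_i\widehat{\beta_i}$. We have $M_i^2\le M_i$ and $|N_i|^2\le s^{-2}M_i$, while
$\frac1m\sum M_i\le C_0s$. By the Cauchy--Schwarz inequality in $i$ and the
Plancherel theorem, the averages of the first two terms have $L^2$-norms at most
$Cs^{1/2}\max\|\partial f_i\|_{L^2}$ and $Cs^{-1/2}\max\|\alpha_i\|_{L^2}$.

For the third term, make a linear change of variables that turns $q_i(k)$ into
$|k|^2$. This does not change $L^r$-multiplier norms. Each component of $sN_i$
becomes $\ell(k)\ell'(k)/|k|^2$, where $\ell$ and $\ell'$ are linear forms of
norm at most one. By the $L^r$-boundedness of the Riesz transforms, $N_i$ is an
$L^r$-multiplier of norm at most $C/s$. The lemma follows from H\"older's
inequality.
\end{proof}

Let $f:Y\to\R$ and $P:Y\to V^*$ be locally integrable. We call $(f,P)$ a
{\em Sobolev pair} if on each ball it is the $L^1$-limit of pairs $(f_j,df_j)$,
with $f_j$ locally Lipschitz on $Y$. The Sobolev pairs form a linear space that
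is closed under local $L^1$-convergence. By (F1), if $(f,0)$ is a Sobolev pair
then $f$ is constant.

For $a\in C^\infty_c(V)$, put $a*g=\int_Va(w)\,U(w)g\,dw$. This function is smooth
along the orbits. The next proposition says that it is a Sobolev function on $Y$.

\begin{proposition} \label{HW}
If $a\in C_c^\infty(V)$ and $g\in L^1_{loc}(Y)$ then $(a*g,\,(da)*g)$ is a Sobolev
pair.
\end{proposition}

\begin{proof}
For $\Lambda>0$, let $E_\Lambda$ be the compact set of vectors $v(\xi)$ with
$\|\xi\|\le\Lambda$ and
\begin{equation} \label{elliptic}
\cB_\xi(\eta)\ge\Lambda^{-1}\|\eta\|^2\qquad\text{for all }\eta\in V^*.
\end{equation}
The sets $E_\Lambda$ cover almost all of $V$. To see this, recall Alexandrov's
theorem that $L=\frac12\|\cdot\|^2$ is twice differentiable at almost every $v$.
As $L$ has quadratic growth, at such a point we have
$L(v+w)\le L(v)+\xi(w)+C_v\|w\|^2$ for all $w$, where $\xi=DL(v)$. Taking Legendre
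transforms gives \eqref{elliptic} for large $\Lambda$.

Put $A_v=\int_0^1U(tv)\,dt$ and, for $\theta\in L^1(V)$, put
$A_\theta=\int_V\theta(v)A_v\,dv$. Let $E\subset E_\Lambda$ have positive Lebesgue
measure and take $\theta=1_E/|E|$. Let $g=\Theta(W)$, where $W$ is a weight. We
claim that
\begin{equation} \label{claim}
(A_\theta g,\,A_\theta\,dg)\ \text{ is a Sobolev pair.}
\end{equation}

Fix a ball $B$ and a function $\zeta\in\Lip_c(Y)$ that equals one near $B$. Given
$v\in E$, choose $\xi$ as in the definition of $E_\Lambda$, and let $g^\eps_t$ be
as in \eqref{geps}. Put
\[
G_v=\int_0^1g^\eps_t\,dt,\qquad f_v=\zeta\,(G_v-A_vg).
\]
The function $G_v$ is locally Lipschitz. By the group law, $A_vg$ has orbital
gradient $A_v\,dg$. The following estimates are uniform in $v\in E$.

First, \eqref{L2} gives $\|G_v-A_vg\|_{L^2}\le C\eps^{(p-1)/2}$. From
\eqref{elliptic} and \eqref{L1},
\[
\int_0^1\!\!\int_Y\|dg^\eps_t\|^2\,d\nu\,dt\le
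\frac\Lambda{\eps^2}\int_0^1\!\!\int_Y\cB_\xi(\eps\,du_t)\,e^{-u_t}\,d\nu\,dt
\le C\eps^{p-2},
\]
so
\begin{equation} \label{est1}
\|\partial f_v\|_{L^2}\le C\eps^{(p-2)/2}.
\end{equation}
Next, $dG_v(v)=\int_0^1D_vg^\eps\,dt+g^\eps_0-g^\eps_1$ and
$A_v\,dg(v)=g-U(v)g$. Thus $\partial f_v(v)=\alpha_v+\beta_v$, where
\[
\alpha_v=\zeta\,(g^\eps_0-g)-\zeta\,\bigl(g^\eps_1-U(v)g\bigr)
+(G_v-A_vg)\,d\zeta(v),\qquad
\beta_v=\zeta\int_0^1D_vg^\eps\,dt .
\]
By \eqref{L1}, $\|\beta_v\|_{L^1}\le C\eps^{p-1}$. By \eqref{HJeq} and the
gradient bound in Proposition~\ref{key}, $\|\beta_v\|_{L^\infty}\le C/\eps$.
Together with \eqref{L2}, this gives
\begin{equation} \label{est2}
\|\alpha_v\|_{L^2}\le C\eps^{(p-1)/2},\qquad
\|\beta_v\|_{L^r}\le C\eps^{p/r-1}.
\end{equation}

Take $s=\eps^{1/2}$ and fix $r\in(1,\frac{2p}3)$. Since $E$ is bounded, the mean of
$s^2/((k\cdot v)^2+s^2)$ over $v\in E$ is at most $Cs$, uniformly in the unit
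vector $k$. For fixed $s$, these functions of $v$ are equicontinuous. So for each
$\eps$ we can choose $v_1,\dots,v_m\in E$ that satisfy \eqref{spread}, with $C_0$
independent of $\eps$, in such a way that $\frac1m\sum\delta_{v_i}$ converges
weakly to $\theta\,dv$ as $\eps\to0$. Lemma~\ref{average}, \eqref{est1} and
\eqref{est2} give
\[
\int_B\Bigl\|\frac1m\sum_i\bigl(dG_{v_i}-A_{v_i}dg\bigr)\Bigr\|\,d\nu\le
C\Bigl(\eps^{(2p-3)/4}+\eps^{p/r-3/2}\Bigr).
\]
Both exponents are positive. By the strong continuity of $U$, the locally
Lipschitz functions $\frac1m\sum G_{v_i}$ converge in $L^1(B)$ to $A_\theta g$, and
their differentials converge in $L^1(B)$ to $A_\theta\,dg$. This proves
\eqref{claim}.

By linearity and density, \eqref{claim} holds for all $g\in\Lip_c(Y)$ and all
$\theta\in L^1(V)$. Given $a\in C_c^\infty(V)$, take
$\theta(v)=a(v)-\operatorname{div}(a(v)\,v)$. For smooth $\psi$, and hence for
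continuous $\psi$, we have
\[
\int_V\theta(v)\int_0^1\psi(tv)\,dt\,dv
=\int_Va(v)\int_0^1\frac d{dt}\bigl(t\,\psi(tv)\bigr)\,dt\,dv
=\int_Va\,\psi\,dv .
\]
Thus $A_\theta g=a*g$ and, using \eqref{generator},
$A_\theta\,dg=a*dg=(da)*g$. This proves the proposition when $g\in\Lip_c(Y)$. The
general case follows by approximation, since convolution with $a$ or $da$ is
continuous on $L^1_{loc}(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Given a nonnegative $h\in C_c(Y)$, put $g(y)=\int_Vh(\iota_y(w))\,dw$. The
integrand vanishes unless $\varphi(y)+w\in\varphi(\supp h)$, so $g$ is bounded. It
is invariant under all of the operators $U(w)$. If $\int a=1$ then $a*g=g$ and
$(da)*g=0$. By Proposition~\ref{HW} and (F1), $g$ is almost everywhere constant.

By \eqref{fubini}, $\int_{Y_0}g\,d\nu=\int_Yh\,d\nu$. Hence
$0<\nu[Y_0]<\infty$, and for almost all $y$,
\[
\int_Vh(\iota_y(w))\,dw=\frac1{\nu[Y_0]}\int_Yh\,d\nu .
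\]
Letting $h$ run through a countable dense family, we find a point $y$ for which
$\iota_y$ pushes Lebesgue measure forward to $\nu/\nu[Y_0]$. The image of
$\iota_y$ is closed and $\nu$ has full support, so $\iota_y$ is an isometry onto
$Y$. Its inverse is $\varphi-\varphi(y)$.
\end{proof}

\begin{remark}
1. The inequality $p>\frac32$ was used twice: in Step 3 of
Lemma~\ref{derivative}, and in the choice of $s$ and $r$ in
Proposition~\ref{HW}. Proposition~\ref{key}, and the existence and uniqueness of
the maps $T_v$, only require $V$ to be strictly convex. We know of no
counterexample to Theorem~\ref{rigid} or Theorem~\ref{main} for any norm. \\
2. The tangent cone in Lemma~\ref{family} was chosen to have a chart of maximal
dimension. On another tangent cone, the limit of a chart of $X$ might have too
few components to be a chart. We have not excluded this, which is why
Theorem~\ref{main} concerns one tangent cone rather than all of them.
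\end{remark}

\appendix
\section*{Appendix: Transport with penalized marginals}
\def\thesection{A}
\setcounter{equation}{0}

Here we prove the existence and duality statements that were used in
Proposition~\ref{key}. The argument is a standard one in Kantorovich duality,
but we need to keep track of the growth at infinity. We use the notation of
Section~\ref{HJ}.

\begin{lemma} \label{variational}
Let $W$ be a weight and let $\eps\in(0,1]$. The functional \eqref{J} attains its
minimum $J_0$ at some $\pi$, whose marginals have finite entropy and finite first
moment. There is a locally Lipschitz function $u_0$ of at most linear growth
such that \eqref{EL} and \eqref{growth} hold, and such that $\pi$ is concentrated
on $\Sigma$. The constant in \eqref{growth} only depends on $(Y,d,\nu,o)$, on $W$
and on upper bounds for $\|\xi\|$ and $-J_0$.
\end{lemma}

\begin{proof}
Write $c=c_\xi$. By \eqref{cost},
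\[
\frac{c(x,y)}\eps+2W(x)-\frac{|x|+|y|}2\ \ge\ \frac{|x|+|y|}4-C .
\]
The quantity $\Ent(\rho)+\frac12\int|x|\,\rho\,d\nu$ is the entropy relative to
the finite measure $e^{-|x|/2}\nu$, so it is bounded below and weakly lower
semicontinuous. Hence $J$ is lower semicontinuous and its sublevel sets are
tight. This gives a minimizer $\pi$ with the stated finiteness properties.

Let $\pi'$ be the normalized restriction of $\nu\otimes\nu$ to a product of two
bounded sets of positive measure. By convexity and monotone convergence, the
right derivative of $J((1-t)\pi+t\pi')$ at $t=0$ is
\[
\int\Bigl(\frac{c(x,y)}\eps+2W(x)+\log\rho(x)+\log\sigma(y)\Bigr)d\pi'-J_0 .
\]
This must be nonnegative. In particular, $\rho$ and $\sigma$ are positive almost
everywhere, and the functions
\[
\bar u_0=\log\rho+2W-J_0/2,\qquad\bar u_1=-\log\sigma+J_0/2
\]
are locally integrable. Let $A_0$ and $A_1$ be their sets of Lebesgue points.
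Letting the two bounded sets be small balls, we obtain
$\bar u_1(y)\le\bar u_0(x)+c(x,y)/\eps$ on $A_0\times A_1$. Define
\begin{equation} \label{conj}
u_1(y)=\inf_{x\in A_0}\Bigl[\bar u_0(x)+\frac{c(x,y)}\eps\Bigr],\qquad
u_0(x)=\sup_{y\in Y}\Bigl[u_1(y)-\frac{c(x,y)}\eps\Bigr].
\end{equation}
Then $u_1\ge\bar u_1$ on $A_1$ and $u_0\le\bar u_0$ on $A_0$. It follows that
$u_1(y)=\inf_x[u_0(x)+c(x,y)/\eps]$, in agreement with \eqref{HJeq}. On
$A_0\times A_1$,
\[
0\le c/\eps+u_0(x)-u_1(y)\le c/\eps+\bar u_0(x)-\bar u_1(y),
\]
and the $\pi$-integral of the right-hand side is $J(\pi)-J_0=0$. So $\pi$ is
concentrated on $\Sigma$, and $u_i=\bar u_i$ almost everywhere. This is
\eqref{EL}.

We turn to the bounds. By doubling, $\nu[B_1(z)]\ge e^{-C(1+|z|)}$. The functions
$e^{\bar u_0-2W}$ and $e^{-\bar u_1}$ both have integral $e^{-J_0/2}$. Each ball
$B_1(z)$ therefore contains a point of $A_0$ at which $\bar u_0\le C(1+|z|)$, and
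a point of $A_1$ at which $\bar u_1\ge-C(1+|z|)$. From \eqref{conj},
\[
\eps u_1(y)\le C(1+|y|),\qquad\eps u_0(x)\ge-C(1+|x|).
\]
Since $c\ge\frac14d^2-C$, it follows that $|\eps u_0(x)|\le C(1+|x|)$, that the
supremum in \eqref{conj} can be restricted to $d(x,y)^2\le C(1+|x|)$, and that
the latter inequality holds on $\Sigma$. Hence
$f_0(x)=\sup_y[f_1(y)-\frac12d(x,y)^2]$ is locally Lipschitz, with
$|\nabla f_0|^2(x)\le C(1+|x|)$.

Finally, suppose that $x$ attains the infimum that defines $Q_tf_0(y)$, and put
$\ell=d(x,y)$. Then $\ell^2/2t\le f_0(y)-f_0(x)\le C\ell\,(1+|y|+\ell)^{1/2}$,
which for $t\le1$ gives $\ell/t\le C(1+|y|)^{1/2}$. Thus
$|\nabla f_t|^2(y)\le C(1+|y|)$, and \eqref{growth} follows from \eqref{ut}.
\end{proof}

\end{document}
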